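\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
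\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\LT}{\mathrm{LT}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}

\title{Torsion exponents of invertible $K(n)$-local spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponent of the total homotopy of an invertible $K(n)$-local spectrum, up to a factor depending only on the prime $p$ and the height $n\geq 2$, with a restriction when $n=p=2$. For odd $p$ the answer is $|b(b-1)|_p^{-1}$, where $b$ is the determinant weight of the spectrum. This solves Hopkins' $p$-adic interpolation problem for exponents. We also show that the cohomology of the norm one subgroup of the Morava stabiliser group, with coefficients in the $a$-th power of the Hodge bundle, is killed by a fixed multiple of $a(a-n)$.
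\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Picard group $\Pic_n$ of the $K(n)$-local category is a $p$-adic space of weights for stable homotopy theory \cite{HMS}. Hopkins proposed to grade the homotopy groups of the $K(n)$-local sphere over this group, and to describe their size by $p$-adic analytic functions of the weight \cite{StrInterpolation}. These groups are the ordinary homotopy groups of the invertible $K(n)$-local spectra. In this article we solve the problem at all heights, up to a bounded factor, when size is measured by the exponent.

More precisely, we compute the least power of $p$ which kills all the homotopy groups of an invertible spectrum. It is governed by a function with two simple poles, one at the sphere and one at its Gross--Hopkins dual. The main step is an annihilation theorem for the cohomology of the Morava stabiliser group which is uniform in the weight.

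\subsection{Background}

At height one and for odd $p$, the group $\pi_{2t-1}L_{K(1)}S$ is cyclic of order $p|t|_p^{-1}$ when $t$ is a non-zero multiple of $p-1$. This formula extends to $p$-adic values of $t$, and it is the model for Hopkins' problem. At height two and for $p\geq5$ there are complete calculations \cite{SY}, \cite{Behrens}. Using \cite{SY}, Hovey and Strickland found that the Picard-graded groups need not be finitely generated \cite[\S 15]{HS}, see also \cite{GLi}. Their orders are therefore not a suitable invariant. The exponent, which agrees with the order at height one, remains meaningful.

At arbitrary height, Barthel, Schlank, Stapleton and Weinstein computed the rational homotopy of $L_{K(n)}S$ \cite{BSSW} and the algebraic Picard group \cite{BSSWPic}. The groups $\pi_tL_{K(n)}S$ with $t\in\Z$ are shown to be finitely generated in \cite{OAI}. The work closest to ours is that of J.~Li \cite{JLi} on the infinite cyclotomic extension of $L_{K(n)}S$. He proves, for odd $p$ and each integer $a\neq0,n$, that the cohomology of the norm one subgroup with coefficients in $\pi_{2a}E$ vanishes rationally. To control exponents one needs bounds which are uniform in $a$ and which hold for $p$-adic $a$. For $n\geq3$ we know of no earlier example of an invertible spectrum whose homotopy is killed by a single power of $p$.

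\subsection{Statement of the main results}

Fix a prime $p$ and a height $n\geq2$. Let $E$ be the Morava $E$-theory of the Honda formal group over $\F_{p^n}$. Let $\fm$ be the maximal ideal of $E_0=W(\F_{p^n})[[u_1,\ldots,u_{n-1}]]$, and let $\omega=E_2$ be the module of invariant differentials. Write $\bS=\cO_D^\times$ for the stabiliser group and $\bG=\bS\rtimes\Gal(\F_{p^n}/\F_p)$. We denote by $\det:\bS\to\Z_p^\times$ the reduced norm or its inverse, the sign being fixed by the Gross--Hopkins isomorphism
\begin{equation}\label{eqGH}
\Omega^{n-1}_{E_0/W(\F_{p^n})}\cong\omega^{n}\otimes\det
\end{equation}
of \cite{GH}, \cite{StrGH}. We put $\bS^1=\ker(\det)$.

\subsubsection{Exponents of invertible spectra}

The powers $\omega^a$ are defined by continuity for $a$ in $\cZ=\varprojlim_k\Z/p^k(p^n-1)$. In numerical expressions, $a$ stands for its image in $\Z_p$. Let $X\in\Pic_n$, suspended if necessary so that its completed $E$-homology is even. If $(n,p)\neq(2,2)$, the main theorem of \cite{BSSWPic} (see \S 1.2 there) gives a unique $a\in\cZ$ and a unique continuous character $\psi_X:\Z_p^\times\to1+p\Z_p$ such that
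\begin{equation}\label{eqPic}
E_0X\cong\omega^a\otimes\psi_X(\det).
\end{equation}
If $(n,p)=(2,2)$, we only consider those $X$ for which \eqref{eqPic} holds. They form a subgroup of index at most $2$.

Let $\iota:\Z_p^\times\to1+p\Z_p$ be the projection, which is the identity when $p=2$. The sphere has $\psi_X=1$. The determinant sphere $S\langle\det\rangle$ of \cite{BBGS} and the Gross--Hopkins dual $I$ have $\psi_X=\iota$. For a character $\psi$ as above we set
\[
v(\psi)=\min_{x\in\Z_p^\times}v_p(\psi(x)-1),\qquad w(\psi)=v(\psi)+v(\psi\iota^{-1}).
\]
If $p$ is odd then $\psi=\iota^b$ for some $b\in\Z_p$, and $w(\psi)=2+v_p(b(b-1))$. Finally, let $e(X)$ be the least $e$ such that $p^e\pi_*X=0$, with $e(X)=\infty$ if there is none.

\begin{theorem}[Theorem \ref{TheoExponent}]\label{TheoIntroExponent}
There is a constant $c=c(n,p)$ such that, for every invertible $K(n)$-local spectrum $X$ as above,
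\[
w(\psi_X)-c\leq e(X)\leq w(\psi_X)+c.
\]
\end{theorem}

Thus $e(X)=\infty$ exactly when the Morava module of $X$ is a limit of suspensions of that of the sphere or of that of $I$. Here is a special case.

\begin{corollary}
For every integer $b\neq0,1$, all the homotopy groups of $S\langle\det\rangle^{\otimes b}$ are killed by $p^c\,b(b-1)$, where $c$ depends only on $n$ and $p$.
\end{corollary}

\begin{remark}
The symmetry $b\mapsto1-b$ corresponds to Gross--Hopkins duality $X\mapsto I\otimes X^{-1}$. The homotopy of $I\otimes X^{-1}$ is Pontryagin dual to that of the monochromatic layer $M_nX$, so the theorem also gives the exponent of $\pi_*M_nX$. We do not compute $c$. The lower bound concerns all degrees together, and it does not hold in each degree separately.
\end{remark}

\subsubsection{Cohomology of the stabiliser group}

Our cohomological result takes its simplest form for the group $\bS^1$.

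\begin{theorem}[Corollary \ref{CoroNormOne}]\label{TheoIntroCoh}
For every $i\geq0$ there is a constant $c=c(n,p,i)$ such that $p^c\,a(a-n)$ kills $H^i(\bS^1,\omega^a)$ for all $a\in\cZ$.
\end{theorem}

In particular, the vanishing theorem of \cite{JLi} also holds for $p=2$.

As in \cite{BSSW} and \cite{JLi}, we pass to Drinfeld's symmetric space and use the Galois action on the Hodge--Tate filtration. Two further arguments are needed. First, the lattice defined by $\omega$ is commensurable with the standard lattice in $\cO(1)$, but the error grows with the power $a$. We remove it with an exact formula for the Hodge norm. Second, the Galois action only gives the annihilator $\prod_{j=0}^{n-1}((n-1)a-nj)$, which has $n-2$ superfluous zeros. We remove these with Lie algebra cohomology. This requires a form of Lazard's comparison theorem which is uniform over the stabilisers in $\GL_n(\Z_p)$ of the points of the building.

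\subsection{Organisation of the paper}

In Section \ref{SecRecollections} we fix our conventions and recall the two towers. Section \ref{SecKey} contains the formula for the Hodge norm and the uniform Lazard comparison. In Section \ref{SecCohomology} we prove the annihilation theorem. In Section \ref{SecHomotopy} we deduce the upper bound of Theorem \ref{TheoIntroExponent} and construct the classes which give the lower bound.

\section{Recollections on the two towers}\label{SecRecollections}

We first introduce the coefficients that we use. Then we recall how their cohomology is related to Lubin--Tate space and to Drinfeld's space.

\subsection{Bounded torsion}

The letter $c$ denotes a non-negative integer which may change from line to line. It may depend on $n$, $p$, the cohomological degree and data declared to be fixed. It never depends on the coefficients or on an auxiliary profinite set. A group is \emph{bounded} if it is killed by $p^c$. Two lattices are \emph{commensurable} if each contains $p^c$ times the other.

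Group cohomology is continuous. The cohomology of spaces and stacks is taken in the v-topology, and $\cO^+\subset\cO$ are the completed structure sheaves. For the product of a rigid space and a profinite set, the pro-\'etale topology gives the same cohomology of $\cO^+$ up to bounded groups, because $\cO^+$ is almost acyclic on affinoid perfectoids in both topologies.

Put $W=W(\overline{\F}_p)$, $F=W[1/p]$ and $F_m=F(\mu_{p^m})$. Let $C$ be the completion of $F_\infty$ and $\chi$ the cyclotomic character. Let $Z$ be a small v-stack over $F$ and $\cL$ a finite locally free $\cO^+$-module on $Z$. If $m\geq2$ and $\gamma$ generates $\Gal(F_\infty/F_m)$ topologically, there is an exact sequence
\begin{equation}\label{eqDescent}
0\to H^{i-1}(Z_C,\cL)/(\gamma-1)\to H^i(Z_{F_m},\cL)\to H^i(Z_C,\cL)^{\gamma=1}\to0.
\end{equation}
The trace shows that the kernel of $H^i(Z,\cL)\to H^i(Z_{F_m},\cL)$ is killed by $[F_m:F]$.

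\begin{lemma}\label{LemmaApprox}
Let $\cL,\cL'$ be finite locally free $\cO^+$-modules on $Z$. Suppose that $p^d$ kills $H^i(Z,\cL')$, that $p^{d'}$ kills $H^{i+1}(Z,\cL')$, and that $\cL/p^k\cong\cL'/p^k$ for $k=d+d'+1$. Then $p^d$ kills $H^i(Z,\cL)$.
\end{lemma}

\begin{proof}
The reduction map $H^i(\cL'/p^k)\to H^i(\cL'/p^{d+1})$ induces multiplication by $p^{d'}$, hence zero, on the quotients $H^{i+1}(\cL')[p^k]\to H^{i+1}(\cL')[p^{d+1}]$. So its image lies in $H^i(\cL')/p^{d+1}$ and is killed by $p^d$. This image contains $H/p^{d+1}$, where $H=H^i(\cL)$. Thus $p^dH=p^{d+1}H$. The group $p^dH$ is derived $p$-complete, so it vanishes.
\end{proof}

\subsection{The Lubin--Tate side}

Put $m_0=v_p(n)+3$.

\begin{definition}
A \emph{coefficient module of weights $(a,b)$}, where $a\in\cZ$ and $b\in\frac1n\Z_p$, is an $\bS$-module $L=\omega^a\otimes_{\Z_p}\Psi$ of the following kind. The module $\Psi$ is a finite free $\Z_p$-linear representation of $\Z_p^\times$ on which every $x\in1+p^{m_0}\Z_p$ acts by $x^b$, and $\bS$ acts on $\Psi$ through $\det$.
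\end{definition}

The modules \eqref{eqPic} are of this form. By \eqref{eqGH}, the central element $z=1+p^{m_0}$ acts on $L$ by $z^{\pm(a-nb)}$. Therefore
\begin{equation}\label{eqCentre}
p^{m_0}(a-nb)\cdot H^i(\bS,L)=0.
\end{equation}

Let $A=W[[u_1,\ldots,u_{n-1}]]$. Its generic fibre $\LT$ is an open ball over $F$. Put $\cX=[\LT/\bS]$. A coefficient module $L$ defines an $\cO^+$-module $\cL=L\otimes_{E_0}\cO^+$ on $\cX$.

\begin{remark}\label{RemContinuity}
For each $N$, the $\bS$-module $\omega^a/\fm^N$ is a locally constant function of $a$. On a quasicompact $Z$ over $\cX$ we have $\fm^N\cO^+\subset p^k\cO^+$ for large $N$. Hence $\cL/p^k$ does not change on $Z$ when $a$ is replaced by a sufficiently close integer.
\end{remark}

\begin{proposition}\label{PropLT}
The kernel of $H^i(\bS,L)\to H^i(\cX,\cL)$ is bounded.
\end{proposition}

\begin{proof}
A $W(\F_{p^n})$-linear retraction of $W$ onto $W(\F_{p^n})$ makes $L$ an equivariant direct summand of $L_A=L\otimes_{E_0}A$. Let $\varepsilon\in H^1(\mathrm{Spa}\,F,\cO^+)$ be the class of \cite[Theorem C]{BSSW}. By \cite[Theorem 3.9.3]{BSSW}, evaluated on a profinite set $S$, the cone of
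\[
(1,\varepsilon):\Cont(S,A)\oplus\Cont(S,A)[-1]\to R\Gamma(\LT\times S,\cO^+)
\]
has bounded cohomology in each degree. The same holds for $L_A$ and $\cL$, since $L_A$ is free over $A$. The class $\varepsilon$ is defined on $\cX$, so we can totalise over the \v{C}ech nerve $\LT\times\bS^\bullet$ of $\LT\to\cX$. We obtain a map
\[
R\Gamma(\bS,L_A)\oplus R\Gamma(\bS,L_A)[-1]\to R\Gamma(\cX,\cL)
\]
whose cone has bounded cohomology in each degree.
\end{proof}

\subsection{The Drinfeld side}

Let $\Lambda=\Z_p^n$, $\Gamma=\GL(\Lambda)$ and $G=\GL_n(\Q_p)$. We view the elements $\ell\in\Q_p^n$ as linear forms, that is, as sections of $\cO(1)$ on $\mathbf{P}^{n-1}_F$. Let $\cH$ be the locus where no non-zero $\ell$ vanishes.

Let $\mathcal{G}$ be the universal $p$-divisible group on $\LT$, with Tate module $T$. Let $\cM\to\LT$ be the $\Gamma$-torsor of isomorphisms $\Lambda\cong T^\vee$. The Hodge--Tate map $T^\vee(1)\to\omega\otimes\cO^+$ gives a surjection $\Lambda\otimes\cO\to\omega\otimes\cO\otimes\Z_p(-1)$ on $\cM$, and hence a map $\cM\to\mathbf{P}^{n-1}_F$.

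\begin{theorem}[{\cite{Faltings}, \cite[\S 6.4 and \S 7]{SW}, cf.\ \cite[Theorem 3.9.1]{BSSW}}]\label{TheoTowers}
This map makes $\cM$ an $\bS$-torsor over $\cH$, so that $\cX\cong[\cH/\Gamma]$. The local system $(\bigwedge^nT)(-1)$ is trivial on $\LT$, and $\bS$ acts on it by the reduced norm or its inverse.
\end{theorem}

A scalar automorphism of $\mathcal{G}$ acts trivially on $\omega^n\otimes\bigwedge^nT$. So the character in the theorem is our $\det$. It follows that, for $a\in\Z$, we have on $\cH$
\begin{equation}\label{eqDrinfeldSheaf}
\cL[1/p]=\cO(a)\otimes_{\Z_p}\Xi.
\end{equation}
Here $\cO(a)$ is the $a$-th power of the line bundle $\cO(1)$, and $\Xi$ is the $\Z_p$-module $\Psi$. An element $\sigma\in\Gal(F_\infty/F)$ acts on $\Xi$ by $\chi(\sigma)^a\Psi(\chi(\sigma))^{-1}$, and $g\in\Gamma$ acts by $\Psi(\det g)^{-1}$.

Let $\cB$ be the building, that is, the space of homothety classes of norms on $\Q_p^n$ \cite{GI}. There is a continuous map $|\cH|\to\cB$ which sends a rank one point $z$ to the norm $\ell\mapsto|\ell(z)|$. Let $x=\|\cdot\|$ be a point of $\cB$ and $M\geq1$ an integer. Write $\rho(\ell,\ell')$ for the least element of $p^{\Z/M}$ which is strictly greater than $\|\ell\|/\|\ell'\|$, and define
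\[
Y_M(x)=\{\,|\ell|\leq\rho(\ell,\ell')\,|\ell'|\ \text{ for all non-zero }\ell,\ell'\,\}\subset\cH.
\]
Choose a finite set $R$ of representatives of $\{p^{-1}<\|\ell\|\leq1\}$ modulo $p^3\{\|\ell\|\leq1\}$, containing an orthogonal basis. The inequalities for $\ell,\ell'\in R$ force $|\ell|$ to depend only on the class of $\ell$, so they imply all the others. Thus $Y_M(x)$ is a rational subdomain of a polydisc, and
\begin{equation}\label{eqFinite}
\text{every $\ell\neq0$ satisfies $|\ell|=|p^k\ell'|$ on $Y_M(x)$, for some $k\in\Z$ and $\ell'\in R$.}
\end{equation}
The construction is $G$-equivariant. Each $Y_M(x)$ contains the preimage of a neighbourhood of $x$, and the preimage of any neighbourhood contains $Y_M(x)$ for large $M$. A non-empty finite intersection of such affinoids will be called \emph{standard}.

\begin{lemma}\label{LemmaHT}
Let $Y$ be a standard affinoid and $S$ a profinite set. There is a Galois equivariant isomorphism, functorial in $Y$ and $S$,
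\[
H^j(Y_C\times S,\cO)\cong\Cont(S,\Omega^j(Y_C))\otimes\Z_p(-j).
\]
Fix $Y$ and a unit ball $\Omega^{j,+}$ of the Banach space $\Omega^j(Y_C)$. Then the map from $H^j(Y_C\times S,\cO^+)$ to this group has bounded kernel, and its image is commensurable with $\Cont(S,\Omega^{j,+})\otimes\Z_p(-j)$.
\end{lemma}

\begin{proof}
When $S$ is a point, the isomorphism is the Hodge--Tate isomorphism \cite{Scholze}, \cite[\S 2]{Heuer}. Embed $Y$ as a rational subdomain of the unit torus. Extracting $p$-power roots of the coordinates gives an affinoid perfectoid $\Z_p^{n-1}$-torsor $\widetilde Y\to Y_C$. Let $\mathcal{K}$ be the Koszul complex of this action on $\cO^+(\widetilde Y)$. Then $\Cont(S,\mathcal{K})$ is almost isomorphic to $R\Gamma(Y_C\times S,\cO^+)$.

By \cite[Lemmas 4.5 and 5.5]{Scholze}, $\mathcal{K}[1/p]$ is the direct sum of the Koszul complex of $\cO(Y_C)$, whose differential is zero, and of an exact complex of Banach spaces. The latter has a continuous contracting homotopy, as $F$ is discretely valued. A fixed power of $p$ makes the homotopy and the projectors integral. We conclude by applying $\Cont(S,-)$.
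\end{proof}

\section{Key lemmas}\label{SecKey}

This section contains the two sources of uniformity. The first controls the lattice $\cL$ when $a$ varies. The second controls group cohomology when the group varies.

\subsection{The Hodge norm}

The lattice $\omega\otimes\cO^+\otimes\Z_p(-1)$ defines a $\Gamma$-invariant norm $|\cdot|_\omega$ on the fibres of $\cO(1)$ at the rank one points of $\cH$. We use the same notation for the induced norm on $\cO(a)$. The relation between the Hodge--Tate map and the building was studied in detail by Fargues \cite{Fargues}. We need the following identity.

\begin{proposition}\label{PropHodge}
Let $d\ell$ be the $\Gamma$-invariant probability measure on $\Lambda\smallsetminus p\Lambda$. The function
\[
z\mapsto\int_{\Lambda\smallsetminus p\Lambda}\log|\ell(z)|_\omega\,d\ell
\]
is constant on the rank one points of $\cH$.
\end{proposition}

\begin{proof}
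Choose bases of $\omega$ and of $\Z_p(1)$. The Hodge--Tate map becomes a linear map $\ell\mapsto\phi_\ell$ from $\Lambda$ to $\cO^+(\cM_C)$, with $|\ell|_\omega=|\phi_\ell|$. For $\ell\neq0$ the function $\phi_\ell$ has no zero.

Let $B\subset\LT_C$ be a closed ball centred at the origin. Its preimage in $\cM_C$ is quasicompact and $\Lambda\smallsetminus p\Lambda$ is compact. So there is an $m$ such that $|\phi_\ell|\geq|p|^{m-1}$ over $B$ for all primitive $\ell$. Let $B_m\to B$ be the $\GL_n(\Z/p^m)$-torsor of level $p^m$, and fix a primitive $\ell$. It defines a point of $\mathcal{G}^\vee[p^m]$ over $B_m$. This point extends to the integrally closed ring $\cO^+(B_m)$, and gives a homomorphism $\mathcal{G}[p^m]\to\mu_{p^m}$ over that ring. By the definition of the Hodge--Tate map, the pullback of $dt/t$ is $\phi_\ell$ modulo $p^m$. Hence there is $\phi\in\cO^+(B_m)$ with $|\phi|=|\phi_\ell|$ over $B$.

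The function $\phi$ is a unit, so its norm $N(\phi)$ is a unit on $B$. As $\Gamma$ acts transitively on primitive vectors, the integral in the statement equals $\log|N(\phi)|/\#\GL_n(\Z/p^m)$ over $B$. A unit on a closed ball has constant absolute value. The balls $B$ exhaust $\LT_C$, and the proposition follows.
\end{proof}

\begin{corollary}\label{CoroGenerator}
Fix a $G$-orbit of standard affinoids. For every $Y$ in this orbit and every $a\in\Z$ there is a section $f$ of $\cO(a)$ on $Y$ such that $p^{-c}\leq|f|_\omega\leq p^c$. In particular, $\cL|_Y$ is commensurable with $\cO^+f\otimes\Xi$.
\end{corollary}

\begin{proof}
Let $R=\{\ell_1,\ldots,\ell_h\}$ satisfy \eqref{eqFinite} on $Y$. We choose these sets as translates of a single one, so that $h$ and the bounds for the $|\ell_i/\ell_1|^{\pm1}$ on $Y$ do not depend on $Y$. By Proposition \ref{PropHodge} there are real numbers $\kappa>0$ and $t_i\geq0$, with $\sum t_i=1$, such that every section $\sigma$ of $\cO(1)$ on $Y$ satisfies
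\begin{equation}\label{eqHodgeLocal}
|\sigma|_\omega=\kappa\prod_i|\sigma/\ell_i|^{t_i}.
\end{equation}
Choose integers $m_i$ with $\sum m_i=a$ and $-h\leq m_i-at_i\leq h$. Choose $k\in\Z$ with $1\leq p^{-k}\kappa^a<p$. Then $f=p^k\prod\ell_i^{m_i}$ has norm
\[
|f|_\omega=p^{-k}\kappa^a\prod_i|\ell_i/\ell_1|^{m_i-at_i},
\]
which is bounded above and below. After increasing $c$ by one, the bounds hold at points of higher rank too.
\end{proof}

\subsection{A uniform Lazard comparison}

Let $\fo\subset M_n(\Q_p)$ be any $\Z_p$-order and let $r\geq3$. Put $H=1+p^r\fo$, and let $\fh$ be the Lie ring $p^{r-2}\fo$. We compare their cohomology by extending the Lazard--Serre and Chevalley--Eilenberg resolutions to a common distribution algebra. This is the technique of Rodrigues Jacinto and Rodr\'iguez Camargo \cite[\S 5.3]{RJRC}, which builds on \cite{Kohlhaase} and \cite{Tamme}. Here we keep track of denominators. Integral comparisons for finitely generated coefficients are proved in \cite{HKN}.

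\begin{proposition}\label{PropLazard}
Let $V$ be a $p$-adically complete and torsion free $\Z_p$-module, with a continuous action of $H$ which is trivial modulo $p^2$. Then $\fh$ acts on $V$ by differentiation, and there is a map
\[
H^i(\fh,V)\to H^i(H,V)
\]
whose kernel and cokernel are killed by $p^{2i}$. It is equivariant for any subgroup of $\fo^\times$ containing $H$ to which the action on $V$ extends.
\end{proposition}

\begin{proof}
Give the elements of $(1+p^{r+j}\fo)\smallsetminus(1+p^{r+j+1}\fo)$ the value $2+j$. This is a $p$-valuation on $H$. Its graded Lie algebra is abelian because $r\geq3$. Let $X_1,\ldots,X_{n^2}$ be a basis of $\fo$, and put $g_k=\exp(p^rX_k)$ and $\beta_k=[g_k]-1\in\Z_p[[H]]$. By \cite[III.2.3]{Lazard}, the formula
\[
\mathrm{val}\Big(\sum_\alpha c_\alpha\beta^\alpha\Big)=\min_\alpha\,(v_p(c_\alpha)+2|\alpha|)
\]
defines a valuation on $\Z_p[[H]]$ which does not depend on the basis. Its graded ring is the polynomial ring over $\F_p$ on the symbols of $p$ and of the $\beta_k$.

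Let $\cD$ be the $p$-adic completion of the subring $\{\mathrm{val}\geq0\}$ of $\Z_p[[H]][1/p]$. Then $\cD/p$ is the polynomial ring on the classes of the $\beta_k/p^2$. The hypothesis on $V$ makes it a $\cD$-module. The map $X\mapsto p^{-2}\log[\exp(p^2X)]$ is a homomorphism of Lie rings $\fh\to\cD$ \cite[IV.3.2]{Lazard}. It sends $p^{r-2}X_k$ to an element congruent to $\beta_k/p^2$ modulo $p$.

The base change to $\cD$ of the Chevalley--Eilenberg resolution of $\Z_p$ therefore reduces modulo $p$ to the Koszul resolution of $\F_p$. Its terms are complete and torsion free, so it is a free resolution of $\Z_p$ over $\cD$. Thus restriction gives $\Ext^i_\cD(\Z_p,V)\cong H^i(\fh,V)$.

By the theorem of Lazard and Serre (\cite[V.2.1.1 and V.2.2.2]{Lazard}, see also \cite[Theorem 5.7]{RJRC}), the Koszul complex on the symbols of the $\beta_k$ lifts to a finite free resolution $(P,d)$ of $\Z_p$ over $\Z_p[[H]]$. The entries of $d$ have valuation at least $2$. So $(\cD\otimes P,p^{-2}d)$ is a complex over $\cD$. It also reduces to the Koszul resolution modulo $p$, hence it resolves $\Z_p$. Multiplication by $p^{2i}$ in degree $i$ is a map of resolutions $(P,d)\to(\cD\otimes P,p^{-2}d)$. In terms of $\Hom(P,V)$, the restriction $\Ext^i_\cD(\Z_p,V)\to H^i(H,V)$ is therefore
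\[
p^{2i}:\ker d/\operatorname{im}(p^{-2}d)\to\ker d/\operatorname{im}d.
\]
Its composites with the projection in the other direction both equal $p^{2i}$. This bounds the kernel and the cokernel. Finally, the ring maps $U(\fh)\to\cD\leftarrow\Z_p[[H]]$ commute with conjugation by $\fo^\times$, which gives the equivariance.
\end{proof}

\section{Cohomology}\label{SecCohomology}

We prove two bounds for $H^i(\cX,\cL)$ and then combine them. Throughout, $L=\omega^a\otimes\Psi$ is a coefficient module of weights $(a,b)$.

\subsection{The Galois bound}

\begin{proposition}\label{PropGalois}
The group $H^i(\cX,\cL)$ is killed by $p^c\prod_{j=0}^{n-1}(a-b-j)$.
\end{proposition}

\begin{proof}
Put $s=a-b$. We may assume that $s\notin\{0,\ldots,n-1\}$. Fix a $G$-orbit of standard affinoids. We first prove the following claim, for $Y$ in this orbit and $S$ profinite.
\begin{itemize}
\item[$(*)$] The group $H^j(Y\times S,\cL)$ is killed by $p^c(s-j+1)$ if $1\leq j\leq n$, and it is bounded for the other values of $j$.
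\end{itemize}
By Remark \ref{RemContinuity} and Lemma \ref{LemmaApprox} it suffices to prove $(*)$ for $a\in\Z$. By Corollary \ref{CoroGenerator} we may then replace $\cL$ by $\cO^+\otimes\Xi$, and after a translation we may regard $Y$ as fixed.

Tate's normalised traces \cite[\S 3.1]{Tate} give decompositions $C=F_m\oplus C_m'$ for large $m$. A topological generator $\gamma$ of $\Gal(F_\infty/F_m)$ has the property that $\gamma-1$ is invertible on $C_m'$, with inverse of norm at most a constant $c_0$ independent of $m$. Fix $m\geq m_0$ such that $|\chi(\gamma)^t-1|<c_0^{-1}$ for all $t\in\frac1n\Z_p$.

By Lemma \ref{LemmaHT}, up to bounded groups $H^j(Y_C\times S,\cO^+\otimes\Xi)$ is a direct sum of copies of the unit ball of
\[
\Cont(S,\Omega^j(Y))\,\widehat\otimes_F\,(F_m\oplus C_m'),
\]
on which $\gamma$ acts by $1\otimes\chi(\gamma)^{s-j}\gamma$. On the second summand, this operator minus the identity has an inverse of norm at most $c_0$. On the first summand it is the non-zero scalar $\chi(\gamma)^{s-j}-1$, which has the valuation of $p^m(s-j)$. So the invariants of $\gamma$ are bounded, and its coinvariants are killed by $p^c(s-j)$. Both are bounded for $j\geq n$, since then $\Omega^j=0$. Now $(*)$ follows from \eqref{eqDescent}.

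The affinoids $Y_1(x)$, where $x$ runs over the vertices of $\cB$, cover $\cH$. Their non-empty finite intersections fall into finitely many $G$-orbits. Each term of the \v{C}ech nerve of $\bigsqcup_xY_1(x)\to[\cH/\Gamma]$ is a disjoint union of spaces $Y\times S$, where $Y$ is such an intersection and $S$ is profinite. So the $j$-th row of the descent spectral sequence satisfies the bound of $(*)$. Each row contributes at most one graded piece to $H^i(\cX,\cL)$, which proves the proposition.
\end{proof}

\subsection{The Lie algebra bound}

Fix $\lambda\in1+p\Z_p$ and a real number $\delta>0$. We say that $L$ is \emph{$(\lambda,\delta)$-generic} if $\lambda$ acts on $\Psi$ by a scalar $\mu$, and $|\mu-\lambda^k|\geq\delta$ for all integers $k$ with $-n-2\leq k\leq n+2$.

\begin{lemma}\label{LemmaLocalLie}
Fix a $G$-orbit in $\cB$ and an integer $M\geq8$. Let $x$ lie in this orbit, with stabiliser $\Gamma_x\subset\Gamma$, and let $L$ be $(\lambda,\delta)$-generic. Then $H^i([Y_M(x)_C/\Gamma_x],\cL)$ is bounded, uniformly in $x$ and $L$.
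\end{lemma}

\begin{proof}
By Remark \ref{RemContinuity} and Lemma \ref{LemmaApprox} we may assume that $a\in\Z$. Write $Y=Y_M(x)$ and $x=\|\cdot\|$.

\emph{Step 1: coordinates.} Any two norms have a common orthogonal basis \cite{GI}. Choose such a basis $e_1,\ldots,e_n$ for $\|\cdot\|$ and for the norm $\|\cdot\|_\Lambda$ defined by $\Lambda$. Order it so that $\|e_i\|_\Lambda/\|e_i\|$ is maximal for $i=n$. Rescale the norm and the basis so that $p^{-1}<\|e_i\|\leq\|e_n\|=1$. Put $y_i=e_i/e_1$ for $i\geq2$, and $y=y_n$. The tuple $(\|e_i\|)_i$ takes finitely many values as $x$ varies, and it determines $Y$ in the coordinates $y_i$. We may therefore regard $Y$ and its coordinates as fixed.

Let $\fo$ be the order of the endomorphisms of $\Q_p^n$ which increase neither norm. It is spanned by multiples of the matrix units, and $\Gamma_x=\fo^\times$. Let $\tau=\mathrm{diag}(1,\ldots,1,\lambda)\in\fo^\times$. Let $N$ be the endomorphism which sends $e_n$ to $e_1$ and kills the other $e_i$. Our ordering gives $N\in\fo$, and the inequality $\|e_1\|>p^{-1}$ gives $N\notin p\fo$. The element $\tau$ acts on $Y$ by $y\mapsto\lambda y$, and $N$ acts infinitesimally by $\partial=\partial/\partial y$. Both leave the other coordinates and the section $e_1^a$ of $\cO(a)$ unchanged.

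\emph{Step 2: the lattices.} Put $\varrho_i=\|e_i\|/\|e_1\|$, so that $|y_i|\leq p^{1/8}\varrho_i$ on $Y$. Moving each $y_i$ by at most $p^{-1/2}\varrho_i$ changes none of the values $|\ell/e_1|$. So $Y$ contains the polydisc with these radii around each of its points, and by \eqref{eqHodgeLocal} the norm $|e_1^a|_\omega$ is constant on that polydisc. Hence Cauchy's estimates for these radii hold for the supremum norm of $|\cdot|_\omega$ on sections $\phi\,e_1^a$, for every $a$.

Let $V_0$ be the unit ball of this norm in $\cO(a)(Y_C)\otimes\Xi$, and put $V_j=\bigoplus_{\#J=j}V_0\,dy_J$. An element $g\in1+p^r\fo$ satisfies $|g\ell-\ell|\leq p^{1-r}|\ell|$ on $Y$ for all $\ell$. It therefore multiplies $e_1^a$ and each $y_i$ by a function congruent to $1$ modulo $p^{r-1}$. By Cauchy's estimates we can fix $r\geq3$, independently of $x$ and $L$, such that $H=1+p^r\fo$ preserves each $V_j$ and acts trivially on $V_j/p^2$. Let $\Gamma'$ be the subgroup generated by $H$ and $\tau$. It preserves each $V_j$. The index of $H$ in $\Gamma_x$ is at most $p^{rn^2}$, so by transfer it suffices to treat $[Y_C/\Gamma']$.

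Consider the spectral sequence $E_1^{q,j}=H^j(Y_C\times\Gamma'^q,\cL)$ which converges to the cohomology of $[Y_C/\Gamma']$. By Lemma \ref{LemmaHT}, its $j$-th row maps to the complex of continuous cochains of $\Gamma'$ with values in $V_j[1/p]$. The compatibility with the differentials follows from functoriality, as it can be checked at the points of $\Gamma'^q$. By the same lemma and Corollary \ref{CoroGenerator}, the kernel of this map is bounded and its image is commensurable with $\Cont(\Gamma'^q,V_j)$. We are reduced to proving that $H^q(\Gamma',V_j)$ is bounded.

\emph{Step 3: a homotopy.} We identify $\phi\,e_1^a$ with $\phi$, and we display only the variable $y$. Then $\tau$ acts on $V_0$ by $\phi(y)\mapsto\mu^{-1}\phi(\lambda y)$. Define
\[
\mathcal{I}\phi=\int_y^{\lambda y}\phi=\sum_{k\geq0}\frac{((\lambda-1)y)^{k+1}}{k+1}\,\frac{\partial^k\phi}{k!}.
\]
We have $|(\lambda-1)y|\leq p^{-7/8}\varrho_n$, while $\partial^k/k!$ has norm at most $(p^{-1/2}\varrho_n)^{-k}$. So $\mathcal{I}$ is an operator of norm at most $p^c$ on $V_0[1/p]$. Taylor's formula gives
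\[
\mathcal{I}\partial=\mu\tau-1,\qquad\partial\mathcal{I}=\lambda\mu\tau-1.
\]
Let $\fh=p^{r-2}\fo$ and $\fn=\Z_p\,p^{r-2}N$. The element $\tau$ acts on $\fn$ by $\lambda^{-1}$. The two identities show that each of $H^0(\fn,V_0)$ and $H^1(\fn,V_0)$ is killed by $p^c(\tau-\mu^{-1}\lambda^k)$, for some $k$ between $-2$ and $2$.

\emph{Step 4: conclusion.} The quotient $\fh/\fn$ is free. The Hochschild--Serre filtration attached to the subalgebra $\fn$ \cite{HochschildSerre} gives a $\tau$-equivariant spectral sequence
\[
H^l\Big(\fn,\Hom\big({\textstyle\bigwedge^m}(\fh/\fn),V_j\big)\Big)\Longrightarrow H^{l+m}(\fh,V_j).
\]
The module $\bigwedge^m(\fh/\fn)$ is graded by the cocharacter $t\mapsto\mathrm{diag}(1,\ldots,1,t)$, with weights between $1-n$ and $n-1$, and $N$ lowers the weight by one. The forms $dy_J$ are killed by $N$, and $\tau$ multiplies them by $1$ or $\lambda$. Thus the coefficients above have a filtration of length at most $2n$, whose graded pieces are sums of copies of $V_0$ with the action of $\tau$ twisted by some $\lambda^k$, where $-n\leq k\leq n$. Put
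\[
P(t)=\prod_{k=-n-2}^{n+2}(t-\mu^{-1}\lambda^k).
\]
By Step 3, $p^cP(\tau)^c$ kills $H^q(\fh,V_j)$. By Proposition \ref{PropLazard} the same holds for $H^q(H,V_j)$. The restriction $H^q(\Gamma',V_j)\to H^q(H,V_j)$ has bounded kernel, and $\tau$ fixes its image. So $p^cP(1)^c$ kills $H^q(\Gamma',V_j)$. Since $|P(1)|\geq\delta^{2n+5}$, this group is bounded.
\end{proof}

\begin{proposition}\label{PropLie}
For fixed $\lambda$ and $\delta$, the groups $H^i(\cX,\cL)$ are bounded uniformly over all $(\lambda,\delta)$-generic $L$.
\end{proposition}

\begin{proof}
By \eqref{eqDescent} it suffices to treat $\cX_C$. Let $(L_\alpha)$ be a family in which every generic module occurs infinitely often. Let $\mathcal{F}$ be the sheaf on $\bigsqcup_\alpha\cX_C$ which equals $\cL_\alpha$ on the $\alpha$-th component. The quotient $\Delta=G\backslash\cB$ is a compact Hausdorff space, and there is a continuous map $\pi:\bigsqcup_\alpha|\cX_C|\to\Delta$.

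Fix an orbit $O\subset\cB$. It is uniformly discrete, so for large $M$ the affinoids $Y_M(x)$ with $x\in O$ are pairwise disjoint. As $M$ grows, their unions are cofinal with the preimages in $\cH$ of the neighbourhoods of $O\in\Delta$. Hence every germ of $R^i\pi_*\mathcal{F}$ at $O$ comes from an element of
\[
\prod_\alpha\prod_{x\in\Gamma\backslash O}H^i([Y_M(x)_C/\Gamma_x],\cL_\alpha)
\]
for some large $M$. By Lemma \ref{LemmaLocalLie} this product is killed by a power of $p$. So the sheaves $R^i\pi_*\mathcal{F}$ are torsion.

On a compact Hausdorff space, cohomology commutes with filtered colimits of sheaves. The Leray spectral sequence now shows that $\prod_\alpha H^i(\cX_C,\cL_\alpha)$ is a torsion group. Every factor occurs infinitely often, so a single power of $p$ kills all of them.
\end{proof}

\subsection{The annihilation theorem}

\begin{theorem}\label{TheoAnnihilation}\leavevmode
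\begin{enumerate}
\item For every coefficient module $L$ of weights $(a,b)$, the group $H^i(\bS,L)$ is killed by $p^c\,b(b-1)$.
\item For every $a\in\cZ$ and every continuous character $\psi:\Z_p^\times\to1+p\Z_p$ with $w(\psi)<\infty$, the group $H^i(\bS,\omega^a\otimes\psi(\det))$ is killed by $p^{c+w(\psi)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We have $a-b-j=((n-1)b-j)+(a-nb)$. So \eqref{eqCentre} and Propositions \ref{PropLT} and \ref{PropGalois} show that $H^i(\bS,L)$ is killed by
\begin{equation}\label{eqProduct}
p^c\prod_{j=0}^{n-1}((n-1)b-j).
\end{equation}
For $0<j<n-1$ the number $j/(n-1)$ is not an integer. Choose a compact open neighbourhood $U\subset\Q_p$ of these $n-2$ numbers which contains no integer between $-n-2$ and $n+2$. If $b\notin U$, the middle factors of \eqref{eqProduct} have bounded valuation and we are done. Suppose that $b\in U$, and take $\lambda=1+p^{m_0}$. It acts on $\Psi$ by $\lambda^b$, and $|\lambda^b-\lambda^k|=|p^{m_0}(b-k)|$. Hence $L$ is $(\lambda,\delta)$-generic for a fixed $\delta$. By Propositions \ref{PropLT} and \ref{PropLie}, the group $H^i(\bS,L)$ is then bounded.

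(2) Write $\psi=\iota^b\eta$ with $b\in\Z_p$. Here $\eta=1$ if $p$ is odd, and $\eta^2=1$ if $p=2$. If $\eta=1$ then $w(\psi)\geq v_p(b(b-1))$, and we apply (1). Suppose that $p=2$ and $\eta\neq1$. We claim that the cohomology is bounded. By (1) we may assume that $b$ lies in a small neighbourhood of some $b_0\in\{0,1\}$. Choose $\lambda\in\{3,5,7\}$ with $\eta(\lambda)=-1$. Then $\psi(\lambda)$ is close to the negative integer $-\lambda^{b_0}$, which is not a power of $\lambda$. So the module is $(\lambda,\delta)$-generic for a fixed $\delta$, and the claim follows as before.
\end{proof}

\begin{corollary}\label{CoroNormOne}
For every $a\in\cZ$, the group $H^i(\bS^1,\omega^a)$ is killed by $p^c\,a(a-n)$.
\end{corollary}

\begin{proof}
Put $b=a/n$. Let $\Psi$ be induced from the character $x\mapsto x^b$ of $1+p^{m_0}\Z_p$, and let $\bS'=\det^{-1}(1+p^{m_0}\Z_p)$. Shapiro's lemma gives
\[
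H^i(\bS,\omega^a\otimes\Psi)=H^i(\bS',\omega^a\otimes{\det}^b).
\]
We have $\bS'=\bS^1\times(1+p^3\Z_p)$, and the central factor acts trivially on $\omega^a\otimes\det^b$. So $H^i(\bS^1,\omega^a)$ is a direct summand of this group. We conclude by Theorem \ref{TheoAnnihilation}(1).
\end{proof}

\section{Homotopy groups}\label{SecHomotopy}

It remains to produce classes of large order and to pass from cohomology to homotopy.

\subsection{Classes of large order}

\begin{lemma}\label{LemmaFunctional}
Let $j\in\{0,1\}$ and $k\geq1$. There are an integer $a_0$ and a continuous $\bS$-invariant surjection $\omega^{a_0}\otimes\det^j\to\Z/p^k$.
\end{lemma}

\begin{proof}
For $j=0$ take $a_0=0$. By \cite[Proposition 2.5.1]{BSSW}, the inclusion $W\subset A$ has a continuous equivariant additive retraction. Restrict it to $E_0$, and compose with a linear retraction $W\to\Z_p$ and with reduction modulo $p^k$.

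For $j=1$ we use the Greek letter construction. Let $v_l\in\omega^{p^l-1}$ be the usual generators. Choose positive integers $i_1,\ldots,i_{n-1}$ inductively so that $v_l^{i_l}$ is invariant modulo $(p^k,v_1^{i_1},\ldots,v_{l-1}^{i_{l-1}})$. Put $t=\sum i_l(p^l-1)$. The iterated connecting homomorphism sends $1$ to an invariant local cohomology class
\[
\xi=\big[v_1^{-i_1}\cdots v_{n-1}^{-i_{n-1}}\big]\in H^{n-1}_\fm(\omega^{-t}/p^k).
\]
The Grothendieck residue does not depend on coordinates. So $\sigma\mapsto\mathrm{Res}(\sigma\xi)$ is a continuous invariant surjection $\Omega^{n-1}_{E_0/W(\F_{p^n})}\otimes\omega^t\to W(\F_{p^n})/p^k$. Compose it with the trace and use \eqref{eqGH}.
\end{proof}

\begin{proposition}\label{PropLower}
Let $a\in\cZ$, let $\psi:\Z_p^\times\to1+p\Z_p$ be a continuous character, and let $j\in\{0,1\}$. For every integer $k$ with $c<k\leq v(\psi\iota^{-j})$, there is $t\in\Z$ such that $H^{n^2}(\bS,\omega^{a+t}\otimes\psi(\det))$ is not killed by $p^{k-c}$.
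\end{proposition}

\begin{proof}
The powers of $\omega$ indexed by the torsion elements of $\cZ$ are the twists of $E_0$ by the characters of $\bS$ of order prime to $p$. The character $\iota(\det)\det^{-1}$ is one of these. So there is $a'\in\cZ$ such that, for all $t$, the module $L=\omega^{a+t}\otimes\psi(\det)$ is isomorphic to $\omega^{a'+t}\otimes\det^j$ modulo $p^k$. The surjection of Lemma \ref{LemmaFunctional} factors through the quotient by $(p^k,\fm^N)$ for some $N$. As $\Z$ is dense in $\cZ$, we can choose $t$ with $a'+t$ so close to $a_0$ that $L$ has an invariant surjection onto $\Z/p^k$.

Fix a uniform open normal subgroup $U\subset\bS$. It is a Poincar\'e duality group of dimension $n^2$, and the adjoint representation of $\bS$ has trivial determinant. By \cite[V.2.5.8]{Lazard} we obtain an $\bS$-invariant surjection
\[
H^{n^2}(U,L)\to H^{n^2}(U,\Z/p^k)=\Z/p^k.
\]
Let $\sigma$ be a preimage of $1$. The class $\mathrm{res}(\mathrm{cor}\,\sigma)=\sum_{g\in\bS/U}g\sigma$ maps to $[\bS:U]$. So the order of $\mathrm{cor}\,\sigma\in H^{n^2}(\bS,L)$ is at least $p^k/[\bS:U]$.
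\end{proof}

\subsection{Proof of the main theorem}

For $X\in\Pic_n$ there is a strongly convergent descent spectral sequence \cite{DH}
\[
E_2^{s,m}=H^s(\bG,E_mX)\Longrightarrow\pi_{m-s}X.
\]
By the Hopkins--Ravenel smash product theorem there is an integer $N$, independent of $X$, such that $E_N^{s,m}=0$ for $s\geq N$; see \cite[\S 2.2]{BSSWPic}. In particular $E_N=E_\infty$. Galois descent gives $H^s(\bS,E_mX)=W(\F_{p^n})\otimes_{\Z_p}H^s(\bG,E_mX)$, so these two groups have the same exponent.

\begin{theorem}\label{TheoExponent}
For every $X\in\Pic_n$ satisfying \eqref{eqPic} we have $w(\psi_X)-c\leq e(X)\leq w(\psi_X)+c$.
\end{theorem}

\begin{proof}
Write $\psi=\psi_X$, and let $(a,b)$ be the weights of $E_0X$. Then $E_{2t}X=\omega^{a+t}\otimes\psi(\det)$, and $E_mX=0$ for odd $m$. Call $t\in\Z$ \emph{resonant} if $p^{v_p(a+t-nb)}>N$. Two distinct resonant integers differ by more than $N$. If $t$ is not resonant, then $E_2^{s,2t}$ is bounded by \eqref{eqCentre}.

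For the upper bound we may assume that $w(\psi)<\infty$. The group $\pi_mX$ has a filtration with graded pieces $E_\infty^{s,m+s}$, where $0\leq s<N$. At most one of these pieces corresponds to a resonant $t$. That piece is killed by $p^{c+w(\psi)}$ by Theorem \ref{TheoAnnihilation}(2), and the others are bounded. Hence $e(X)\leq w(\psi)+c$.

For the lower bound, note that $v(\iota)=1$. So one of the two terms of $w(\psi)$ equals $1$, and the other is $v(\psi\iota^{-j})=w(\psi)-1$ for some $j\in\{0,1\}$. Let $k\leq w(\psi)-1$ be an integer. We must show that $e(X)\geq k-c$, and we may assume that $k$ exceeds any given constant. Proposition \ref{PropLower} gives $t$ such that $E_2^{n^2,2t}$ is not killed by $p^{k-c}$. This $t$ is resonant. Only the differentials $d_r$ with $r<N$ can be non-zero. Those entering or leaving the position $(n^2,2t)$ connect it with a position $(s,2t')$, where $0<|t-t'|\leq N$. Such a $t'$ is not resonant, so these differentials have bounded image. After increasing $c$, the subquotient $E_\infty^{n^2,2t}$ of $\pi_{2t-n^2}X$ is not killed by $p^{k-c}$, as required.
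\end{proof}

\end{document}
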